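\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\Norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dist}{dist}

\title{Boundary vortices and the superlinear Lazer--McKenna conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

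\begin{document}

\begin{abstract}
We prove that the number of solutions of $-\Delta u=g(u)-s\varphi_1-h$ with Dirichlet boundary conditions is unbounded as $s\to+\infty$, on every smooth bounded domain of dimension $n\ge2$. The nonlinearity $g$ has slope less than $\lambda_1$ at $-\infty$, and is subcritical and satisfies the Ambrosetti--Rabinowitz condition at $+\infty$. This settles the superlinear Lazer--McKenna conjecture for such nonlinearities. The solutions come from a minimax over configurations of vortices along the boundary. No limiting profile is needed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Lazer--McKenna conjecture}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain with $C^\infty$ boundary. Let $\lambda_1$ be its first Dirichlet eigenvalue and $\varphi_1>0$ an associated eigenfunction. Given a continuous function $g:\R\to\R$ and $h\in L^\infty(\Omega)$, we denote by $\cN(s)$ the number of bounded weak solutions of
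\begin{equation}\label{P}
\left\{\begin{aligned}
-\Delta u&=g(u)-s\varphi_1-h&&\text{in $\Omega$},\\
u&=0&&\text{on $\partial\Omega$}.
\end{aligned}\right.
\tag{$\mathcal P^s$}
\end{equation}

When $g$ is strictly convex and $g'$ crosses $\lambda_1$ and no other eigenvalue, A.~Ambrosetti and G.~Prodi \cite{AP} showed that there are at most two solutions. A.\,C.~Lazer and P.\,J.~McKenna \cite{LM81,LM83} discovered that, for large $s$, further solutions appear when further eigenvalues are crossed. The count that they predicted for asymptotically linear $g$ was disproved by E.\,N.~Dancer \cite{Dancer}. The superlinear form of their conjecture (see \cite{BMP,DY1}) is the following: \emph{if
\[
\lim_{t\to-\infty}\frac{g(t)}t<\lambda_1,\qquad\lim_{t\to+\infty}\frac{g(t)}t=+\infty,
\]
and $g$ does not grow too fast, then $\cN(s)$ is unbounded as $s\to+\infty$.}

For general superlinear $g$ satisfying the usual compactness conditions, D.\,G.~de Figueiredo and S.~Solimini \cite{dF,dFS} obtained two solutions. B.~Breuer, P.\,J.~McKenna and M.~Plum \cite{BMP} gave a computer-assisted proof of the existence of four solutions for $g(t)=t^2$ on a square. The conjecture was then proved for several explicit nonlinearities:
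\begin{itemize}
\item $\abs t^p$ and $t_+^p+\lambda t$, by E.\,N.~Dancer and S.~Yan \cite{DY1,DY2,DY3};
\item $t_+^p+t_-^q$, by E.\,N.~Dancer and S.~Santra \cite{DS};
\item $e^t$ in the plane, by M.~del Pino and C.~Mu\~noz \cite{dPM};
\item the critical power in high dimension \cite{LYY,WY}.
\end{itemize}
These proofs glue copies of a limiting profile, and rely on knowing the kernel of its linearization. R.~Molle and D.~Passaseo \cite{MP} developed a variational construction for piecewise linear $g$ with a large slope. To our knowledge, the conjecture has remained open for general $g$, even for convex $g$.

\subsection{Multiplicity through vortices}

Let $G(t)=\int_0^tg$. We assume that
\begin{itemize}
\item[$(g_1)$] $\nu=\lim_{t\to-\infty}g(t)/t$ exists in $[-\infty,\lambda_1)$; if $\nu=-\infty$, then $g$ is monotone near $-\infty$;
\item[$(g_2)$] there are $\theta>2$ and $p>1$, with $(n-2)p<n+2$, such that
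\[
0<\theta G(t)\le tg(t)\le Ct^{p+1}\qquad\text{for all large $t$}.
\]
\end{itemize}
Condition $(g_1)$ holds whenever $g'$ has a limit in $[-\infty,\lambda_1)$ at $-\infty$. Condition $(g_2)$ is the standard one of Ambrosetti and Rabinowitz.

\begin{theorem}\label{thm1}
If $g$ is continuous and satisfies $(g_1)$ and $(g_2)$, then for every $h\in L^\infty(\Omega)$,
\[
\limsup_{s\to+\infty}\cN(s)=+\infty.
\]
\end{theorem}

With a mild additional condition, the multiplicity holds for every large $s$.

\begin{theorem}\label{thm2}
If moreover $\nu$ is finite and $tg(t)\le(p+1)G(t)$ for large $t$, then $\cN(s)\to+\infty$ as $s\to+\infty$.
\end{theorem}

\begin{remark}
Neither theorem requires $g$ to be convex, differentiable or asymptotic to a power. The conjecture does not specify its growth restriction, and we take it to be $(g_2)$. We do not treat critical or exponential growth, or barely superlinear functions such as $t\log t$.
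\end{remark}

Our starting point is the work of D.~Smets and J.~Van Schaftingen \cite{SVS} on the desingularization of vortices. They study $-\Delta v=\eps^{-2}(v-q^\eps)_+^p$ with a large threshold $q^\eps$. They bound the energy from above by transplanting a least energy profile. They match this bound from below by splitting the set $\{v>q^\eps\}$ into essential vortices, which each carry a definite energy, and vanishing ones, which carry almost none.

Problem \eqref{P} has the same structure, as already noticed in \cite{DY2,DY3}. For $g(t)=t_+^p$ and $h=0$, the function $v=u+s\varphi_1/\lambda_1$ solves $-\Delta v=(v-s\varphi_1/\lambda_1)_+^p$. Near the boundary the threshold is almost linear. For $n=2$ one recovers the half-plane problem for a translating vortex pair of \cite[\S4]{SVS}, with zero flux constant.

We apply this comparison of upper and lower bounds to a family of test functions made of $k$ vortices that move freely along $\partial\Omega$. It yields a critical value close to $k$ times the energy of one vortex placed where $\abs{\nabla\varphi_1}$ is maximal. Three further ingredients remove the need for a profile.
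\begin{enumerate}
\item Vortices are superposed by taking their maximum. They can then collide at almost no cost.
\item The Nehari manifold is replaced by a condition on the energy of slices.
\item The intersection of the family with a set of well separated vortices is counted modulo $2$, on unordered configurations.
\end{enumerate}
The second ingredient is related to the energy constrained method of F.~Alessio and P.~Montecchiari \cite{AM}, and the third to the use of barycenter spaces by A.~Bahri and J.-M.~Coron \cite{BC}. For Schr\"odinger equations, clusters of peaks were obtained without nondegeneracy, by other means, by J.~Byeon and K.~Tanaka \cite{BT}.

Section~\ref{secThreshold} introduces the functionals. Section~\ref{secHalf} studies one vortex in a half-space, and Section~\ref{secDomain} proves the theorems. The appendix contains the estimates on the thresholds for $\nu=-\infty$.

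\section{Functionals with a threshold}\label{secThreshold}

Set $\mu=\nu$ if $\nu$ is finite, and $\mu=0$ otherwise. After decreasing $\theta>2$, we can write
\[
g(t)=f(t)+M(-t)+\mu t+r(t),
\]
with the following properties.
\begin{itemize}
\item The function $f$ is continuous and vanishes on $(-\infty,0]$. Its primitive $F(t)=\int_0^tf$ satisfies $0<\theta F(t)\le tf(t)\le C(t^2+t^{p+1})$ for $t>0$.
\item The function $M$ is smooth, nondecreasing, and vanishes on $(-\infty,0]$. If $\nu$ is finite, $M=0$. Otherwise $M(t)/t\to\infty$ as $t\to\infty$.
\item For every $\epsilon>0$, $\abs{r(t)}\le\epsilon t_-+C_\epsilon$. If $\nu=-\infty$, $r$ is bounded.
\end{itemize}
Indeed, take $f(t)=g(t)-\mu t$ for $t\ge t_0$, with $t_0$ large. On $[0,t_0]$ take the multiple of a power that makes $f$ continuous and $F(t_0)=G(t_0)-\mu t_0^2/2$. If $\nu=-\infty$, take for $M$ a smooth monotone function at bounded distance from $g(-t)$ on $[0,\infty)$.

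For a threshold $q\ge0$ of class $C^2$, we set $\cL q=-\Delta q+M(q)$ and
\begin{gather*}
B(q,v)=\int_0^v\bigl(M(q)-M(q-t)\bigr)\,dt,\qquad
\cA_q(v)=\int\frac{\abs{\nabla v}^2}2+B(q,v),\\
\cF_q(v)=\int F(v-q),\qquad\cI_q=\cA_q-\cF_q.
\end{gather*}
The function $B(q,\cdot)$ is nonnegative and convex. On $[0,\infty)$ it is nondecreasing, and $B(q,v)\le M(q)v$. Every integral functional $\cI$ in this paper satisfies
\begin{equation}\label{modular}
\cI(v\vee w)+\cI(v\wedge w)=\cI(v)+\cI(w),
\end{equation}
where $\vee$ and $\wedge$ denote the maximum and the minimum.

\begin{lemma}\label{lemLower}
Let $q_1\ge q_2\ge0$ in an open set $O$, let $0\le v\in H^1_0(O)$, and set $Tv=(v-q_1+q_2)_+$. Then $\cF_{q_1}(v)=\cF_{q_2}(Tv)$ and
\begin{equation}\label{identity}
\cA_{q_1}(v)=\cA_{q_2}(Tv)+\cA_{q_1}(v-Tv)+\int(\cL q_1-\cL q_2)\,Tv.
\end{equation}
In particular, if $\cL q_1-\cL q_2\ge-\Lambda(q_1-q_2)$ with $\Lambda\ge0$, then
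\begin{equation}\label{lowering}
\cA_{q_1}(v)\ge\cA_{q_2}(Tv)-\Lambda\Norm v_{L^2}^2.
\end{equation}
\end{lemma}

\begin{proof}
We have $(v-q_1)_+=(Tv-q_2)_+$, and $v-Tv=q_1-q_2$ where $Tv>0$. Hence
\begin{align*}
\abs{\nabla v}^2&=\abs{\nabla Tv}^2+\abs{\nabla(v-Tv)}^2+2\nabla Tv\cdot\nabla(q_1-q_2),\\
B(q_1,v)&=B(q_2,Tv)+B(q_1,v-Tv)+\bigl(M(q_1)-M(q_2)\bigr)Tv.
\end{align*}
An integration by parts gives \eqref{identity}. Since $(q_1-q_2)Tv\le v^2$, \eqref{lowering} follows.
\end{proof}

For $t\ge1$, define $v^{[t]}=v\wedge q+t(v-q)_+$. If $\cL q\ge0$, then \eqref{identity} with $q_2=0$ and the monotonicity of $F(t)/t^\theta$ give
\begin{equation}\label{scaling}
\cA_q(v^{[t]})\le t^2\cA_q(v),\qquad\cF_q(v^{[t]})\ge t^\theta\cF_q(v).
\end{equation}

\section{One vortex in the half-space}\label{secHalf}

For $\sigma>0$ we define $Q_\sigma:[0,1]\to[0,\infty)$ as follows. If $\nu$ is finite, $Q_\sigma(t)=\sigma t/(\lambda_1-\nu)$. Otherwise $Q_\sigma$ is the solution of
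\[
-Q_\sigma''+M(Q_\sigma)=\sigma t,\qquad Q_\sigma(0)=Q_\sigma'(1)=0.
\]
Thus $\cL Q_\sigma$ equals $0$ in the first case and $\sigma t$ in the second. In both cases $Q_\sigma$ is nondecreasing in $t$ and in $\sigma$, $Q_\sigma(t)\le C\sigma t$ and $M(Q_\sigma)\le\sigma$ (see the appendix).

We write $x=(x',x_n)$. We denote by $\cA$, $\cF$ and $J=\cA-\cF$ the functionals with threshold $Q_\sigma(x_n)$. The same functionals for functions $z$ of the $n-1$ variables $(x_2,\dots,x_n)$ are denoted by $\fa$, $\ff$ and $\fj=\fa-\ff$. If $w(t)$ is the slice of $w$ at $x_1=t$, we set
\[
J_+(w)=\int\frac{\abs{\partial_1w}^2}2+\int\fj(w(t))_+\,dt,\qquad\Theta(w)=\int\fj(w(t))_-\,dt.
\]
Then $J=J_+-\Theta$ and $J_+\le\cA$. Lemma~\ref{lemLower} and \eqref{scaling} also apply to slices.

\subsection{The least energy level}

Fix $\rho\in(0,\frac12)$. A function $w\ge0$ in $H^1((0,\rho)^n)$ is \emph{admissible} if it vanishes on all the faces except $\{x_1=0\}$, and if its trace $z=w(0)$ belongs to $H^1_0((0,\rho)^{n-1})$ and satisfies $\fj(z)<0$. We define
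\[
e(\sigma)=e(\sigma,\rho)=2\inf\{J_+(w):w\text{ is admissible}\}.
\]
This level is nonincreasing in $\rho$. It is nondecreasing in $\sigma$: the map $T$ of Lemma~\ref{lemLower}, from a higher threshold to a lower one, does not increase $\fj$ or $\abs{\partial_1w}$.

\begin{lemma}\label{lemCell}
Let $w\ge0$ belong to $H^1_0$ of a cube $\xi+(0,\rho)^n$ at height $H=\xi_n\in[0,\frac12]$.
\begin{enumerate}
\item[(i)] If $w=\sum_iw_i$ is a finite sum of nonnegative $H^1_0$ functions with disjoint supports, and $\Theta(w_i)>0$ for some $i$, then $J_+(w)\ge e(\sigma,\rho)$. One can replace $e(\sigma,\rho)$ by $e(\sigma',\rho)$ if $Q_\sigma(H+\cdot)\ge Q_{\sigma'}$ and $\cL Q_\sigma(H+\cdot)\ge\cL Q_{\sigma'}$ on $(0,\rho)$.
\item[(ii)] Either $\cF(w)\le\frac12\cA(w)$ or $J_+(w)\ge c_0e(\sigma)$, where $c_0=2^{-2/(\theta-2)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two conditions in (i) hold for $\sigma'=\sigma$. For almost every $t$ such that $\fj(w_i(t))<0$, restrict $w_i$ to $\{x_1>t\}$, translate it and apply $T$. The result is admissible for $\sigma'$. The contribution of $\{x_1>t\}$ to $J_+(w_i)$ is therefore at least $e(\sigma')/2$.

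Let $t^+$ be the essential supremum of such $t$, over all $i$. By continuity, the same bound holds on $\{x_1>t^+\}$ for some $i$. In that region every $w_l$ has $\fj\ge0$, so that $\fj(w)\ge\fj(w_i)\ge0$. Hence $\{x_1>t^+\}$ contributes at least $e(\sigma')/2$ to $J_+(w)$. The same holds to the left of the essential infimum, and (i) follows.

For (ii), assume that $\cA(w)<2\cF(w)$ and let $t^{\theta-2}=2$. By \eqref{scaling}, $J(w^{[t]})<0$, so that $\Theta(w^{[t]})>0$. By (i) and by \eqref{scaling} on slices, $e(\sigma)\le J_+(w^{[t]})\le t^2J_+(w)$.
\end{proof}

If $w$ is admissible, we extend it by $z$ for $x_1\le0$ and by $0$ for $x_1\ge\rho$. For $\ell\ge0$ we set
\[
w_\ell(x)=w(\abs{x_1}+\rho-\ell,x_2,\dots,x_n).
\]
Then $w_0=0$, the function $\ell\mapsto\cF(w_\ell)$ is continuous and nondecreasing, and
\begin{equation}\label{sweep}
J(w_\ell)\le2J_+(w),\qquad\cF(w_\ell)\ge2(\ell-\rho)\ff(z).
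\end{equation}

\begin{lemma}\label{lemGrowth}
There is $\alpha>0$, depending only on $n$ and $p$, such that for every $\rho$,
\[
\sigma^\alpha=O(e(\sigma))\quad\text{and}\quad e(\sigma)=o(\sigma^2)\qquad\text{as $\sigma\to\infty$}.
\]
\end{lemma}

\begin{proof}
Choose $0\le\zeta\in C^\infty_c((0,1)^n)$ with a large maximum, and set $w=\sigma t\zeta(\cdot/t)$ for $t<\rho$. Then $\cA(w)\le C\sigma^2t^n$ and $\cF(w)\ge ct^nF(\sigma t)$. Thus $J(w)<0$ for large $\sigma$, and $e(\sigma)\le C\sigma^2t^n$ by Lemma~\ref{lemCell}. Since $t$ is arbitrary, $e(\sigma)=o(\sigma^2)$.

Now let $w$ be admissible. Choose $\ell$ so that $\cF(w_\ell)=2J_+(w)>0$. Then $A:=\cA(w_\ell)$ satisfies $A\le4J_+(w)=2\cF(w_\ell)$. Set $y=(w_\ell-Q_\sigma)_+$. By \eqref{identity} with $q_2=0$, we have $\Norm{\nabla y}_{L^2}^2\le2A$. Moreover
\[
\sigma\int x_ny\le CA.
\]
This follows from \eqref{identity} if $\nu=-\infty$, and from $Q_\sigma y\le w_\ell^2$ and Poincar\'e's inequality otherwise. By the H\"older and Hardy inequalities,
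\[
\int y^{4/3}\le\Bigl(\int x_ny\Bigr)^{2/3}\Bigl(\int\frac{y^2}{x_n^2}\Bigr)^{1/3},
\]
that is, $\Norm y_{L^{4/3}}\le CA^{1/2}(A/\sigma^2)^{1/4}$. We interpolate with Sobolev's inequality in $L^m$, for some subcritical $m>p+1$. We obtain $\beta,\beta'>0$, depending on $n$ and $p$, such that
\[
\frac A2\le\cF(w_\ell)\le C\int(y^2+y^{p+1})\le CA\Bigl(\frac A{\sigma^2}\Bigr)^\beta+CA^{\frac{p+1}2}\Bigl(\frac A{\sigma^2}\Bigr)^{\beta'}.
\]
Hence $4J_+(w)\ge A\ge c\sigma^\alpha$ for $\sigma\ge1$.
\end{proof}

\subsection{An almost optimal path}

Property \eqref{noneg} below is what will allow vortices to overlap.

\begin{proposition}\label{propPath}
Let $\eps,\eta\in(0,1)$, let $\sigma\ge1$ and write $e=e(\sigma)$. There is a continuous nondecreasing path $\gamma:[0,1]\to H^1_0(\{\abs{x'}<R\rho,\ 0<x_n<\rho\})$ of functions radial in $x'$ such that
\[
\gamma(0)=0,\quad J(\gamma(t))\le(1+\eps)e,\quad J(\gamma(1))=-\eta e,\quad\cF(\gamma(1))\le Ce,
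\]
and
\begin{equation}\label{noneg}
J(v)\ge-\eta e\qquad\text{whenever $0\le v\le\gamma(1)$}.
\end{equation}
The constants $R$ and $C$ depend only on $n$ and $\theta$.
\end{proposition}

\begin{proof}
Take $w$ admissible with $2J_+(w)\le(1+\eps/2)e$, and let $z$ be its trace. The function $(1-x_1/\rho)z$ is admissible. By Poincar\'e's inequality, $e\le C\rho\,\fa(z)\le C\rho\,\ff(z)$. Set $N=8/(\theta-2)$. By \eqref{sweep}, $\cF(w_{\bar\ell})=Ne$ for some $\bar\ell\le C\rho$.

Let ${}^*$ denote Schwarz symmetrization in $x'$, for fixed $x_n$. It preserves $\cF$ and the integral of $B$, and it does not increase the Dirichlet integral \cite{BS}. The measures of the superlevel sets of $w_\ell(\cdot,x_n)$ are nondecreasing in $\ell$. Hence $w_\ell^*$ is nondecreasing in $\ell$.

Subdivide $[0,\bar\ell]$ so that $\cF(w_\ell)$ increases by at most $\eps e/2$ on each interval, and join the corresponding functions $w_\ell^*$ by segments. Since $\cA$ is convex and $\cF$ is monotone, $J\le(1+\eps)e$ on this polygon. We continue from its endpoint $W$ along $W^{[t]}$. By \eqref{scaling},
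\[
J(W^{[t]})\le t^2\bigl(J(W)+Ne\bigr)-t^\theta Ne.
\]
The right-hand side decreases for $t\ge1$, and is at most $-e$ at some $t$ depending only on $\theta$. We stop there. We have obtained a nondecreasing path $\Gamma$ of symmetrized functions, along which $J\le(1+\eps)e$ and $\cA\le Ce$.

Set $m(t)=\min\{J(v):0\le v\le\Gamma(t)\}$. The minimum exists by weak lower semicontinuity. The function $m$ is nonincreasing. It is left continuous, as one sees by using $v\wedge\Gamma(t)$ as a competitor. It is right continuous by weak compactness of the minimizers. Hence $m(t^*)=-\eta e$ for some $t^*$.

Let $V$ be a minimizer for $m(t^*)$. We may replace it by $V^*$. By \eqref{modular}, for $t\le t^*$,
\[
J(\Gamma(t)\wedge V)=J(\Gamma(t))+J(V)-J(\Gamma(t)\vee V)\le J(\Gamma(t)).
\]
Moreover $\cF(V)\le\cF(\Gamma(t^*))\le\cA(\Gamma(t^*))+\eta e\le Ce$. We take $\gamma(t)=\Gamma(tt^*)\wedge V$.
\end{proof}

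\subsection{Regular values of the slope}

Given $b>1$ and $\eps,\tau,\rho>0$, we say that $\sigma$ is \emph{regular} if
\begin{equation}\label{regular}
\begin{gathered}
e((1+\tau)^4\sigma)\le(1+\eps)e(\sigma),\qquad e(\sigma)\le b^{10}e(\sigma/b),\\
e(b^2\sigma,\rho/b^2)\ge2e(\sigma).
\end{gathered}
\end{equation}

\begin{lemma}\label{lemRegular}
For every large $b$ and every $\eps>0$ there is $\tau\in(0,1)$ such that, for every $\rho$, there are arbitrarily large regular $\sigma$. Under the assumptions of Theorem~\ref{thm2}, $\tau$ can be chosen so that every $\sigma$ is regular.
\end{lemma}

\begin{proof}
Take $b\ge2$ with $b^\alpha>2$, and set $\varrho_j=e(b^{j+1})/e(b^j)\ge1$. By Lemma~\ref{lemGrowth}, $\varrho_j\ge2$ for infinitely many $j$. We claim that infinitely many of these $j$ also satisfy $\varrho_{j-1},\varrho_{j-2}\le b^5$. Otherwise every large $j$ with $\varrho_j\ge2$ is preceded, within two steps, by an index with $\varrho>b^5\ge2$. Iterating backwards gives $e(b^j)\ge cb^{5j/2}$ for infinitely many $j$. This contradicts Lemma~\ref{lemGrowth}.

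Choose a large integer $m$ with $b^{5/m}\le1+\eps$, and define $\tau$ by $(1+\tau)^4=b^{1/m}$. For $j$ as in the claim, divide $[b^{j-1},b^j]$ into $m$ intervals of ratio $b^{1/m}$. On one of them, $e$ increases by a factor at most $1+\eps$. Its left endpoint $\sigma$ is regular, because
\[
e(\sigma)\le e(b^j)\le b^{10}e(b^{j-2})\le b^{10}e(\sigma/b),\qquad e(b^2\sigma,\rho/b^2)\ge e(b^{j+1})\ge2e(\sigma).
\]

Under the assumptions of Theorem~\ref{thm2}, $M=0$ and $Q_\sigma$ is linear. After slightly increasing $p$, we have $tf(t)\le(p+1)F(t)$ for all $t>0$. Let $\lambda\ge1$. The map $w\mapsto\lambda w$ shows that $e(\lambda\sigma)\le\lambda^2e(\sigma)$, which gives the first two conditions when $(1+\tau)^8\le1+\eps$. Next let $a=\lambda^{-2/(p+1)}$, so that $F(at)\ge\lambda^{-2}F(t)$. The map $w\mapsto aw(\cdot/(\lambda a))$ shows that
\[
e(\sigma,\rho)\le\lambda^{n\frac{p-1}{p+1}-2}\,e(\lambda\sigma,\rho/\lambda).
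\]
The exponent is negative, so the third condition holds for large $b$.
\end{proof}

\section{Several vortices in a bounded domain}\label{secDomain}

Fix an integer $K\ge1$. Let $A=\max_{\partial\Omega}\abs{\nabla\varphi_1}$, attained at $\xi^*$. Fix $b\ge2A/\min_{\partial\Omega}\abs{\nabla\varphi_1}$ as in Lemma~\ref{lemRegular}, and set $\kappa=c_0b^{-10}/6$. We choose, in this order,
\[
\eta,\qquad\eps,\qquad\tau,\qquad\delta,\qquad\rho.
\]
Here $\tau$ is given by Lemma~\ref{lemRegular}, and each of the other parameters is small with respect to $\kappa$, $1/K$ and those that precede it. Finally, $\sigma$ is a large regular value, and
\[
e=e(\sigma),\qquad s=\frac{(1+\tau)^2\sigma}A,\qquad s^\pm=(1+\tau)^{\pm1}s,\qquad\sigma^+=(1+\tau)^4\sigma.
\]
Constants $C$ depend only on $\Omega$, $g$, $h$ and $K$. Constants $C_\tau$ may also depend on $\tau$. The symbol $o(e)$ refers to $\sigma\to\infty$ with the other parameters fixed.

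Let $q^\pm$ be the solutions in $H^1_0(\Omega)$ of $-\Delta q-\mu q+M(q)=s^\pm\varphi_1$. They satisfy $0\le q^-\le q^+$, and $q^\pm=s^\pm\varphi_1/(\lambda_1-\nu)$ if $\nu$ is finite.

If $\nu=-\infty$, choose $t_s\ge\max q^+$ with $g(-t_s)>\Norm{s\varphi_1+h}_{L^\infty}$. In the energy below, we then replace $g(t)$ by $g(t\vee(-t_s))$ and $M(t)$ by $M(t\wedge t_s)$. Testing the modified equation against $(u+t_s)_-$ shows that its solutions satisfy $u\ge-t_s$. This modification does not change $\cI_{q^\pm}$ on nonnegative functions. In both cases the functional
\[
E(u)=\int_\Omega\frac{\abs{\nabla u}^2}2-G(u)+(s\varphi_1+h)u
\]
is of class $C^1$ on $H^1_0(\Omega)$, and its gradient is a compact perturbation of the identity. The functional $E(u)+\int F(u)$ is coercive. Critical points of $E$ are bounded solutions of \eqref{P}. We set
\[
E_0=\inf\{E(u):u\le0\},\qquad\cE=E-E_0.
\]

We shall prove

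\begin{proposition}\label{propMain}
If $\sigma$ is regular and large enough, then for every $k\in\{1,\dots,K\}$ the functional $E$ has a critical point $u_k$ with $\abs{\cE(u_k)-ke}\le3k\eta e$.
\end{proposition}

From now on $k\le K$ is fixed.

\subsection{Comparison of the thresholds}

Near $\partial\Omega$, let $d_0=\dist(\cdot,\partial\Omega)$ and $d=d_0-\frac12d_0^2\Delta d_0$. Extend $d$ to a positive function in $\Omega$. Then
\begin{equation}\label{distance}
\abs{\nabla d}^2=1+O(d),\qquad\Delta d=O(d).
\end{equation}
Let $\pi$ be the projection on $\partial\Omega$. Near $\xi\in\partial\Omega$ we use the chart $\Phi_\xi(x)=(x',d(x))$, where $x'$ is the component of $\pi(x)-\xi$ tangent at $\xi$. At distance $O(\delta)$ from $\xi$, this chart changes the nonnegative densities of $\cA_q$ and $\cF_q$ by a factor between $1-\eps$ and $1+\eps$.

In the chart $\Phi=\Phi_{\xi^*}$ we define $\xi_i'=(5i\delta,0,\dots,0)\in\R^{n-1}$ and
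\begin{gather*}
U_i=\{\abs{x'-\xi_i'}<\delta,\ d<\delta\}\qquad(1\le i\le k),\\
O'=\{\abs{x'}<(5K+3)\delta,\ d<2\delta\},\qquad O=\{\abs{x'}<(5K+5)\delta,\ d<3\delta\}.
\end{gather*}
We write $q_1\succeq q_2$ when $q_1\ge q_2\ge0$ and $\cL q_1-\cL q_2\ge-C_\tau(q_1-q_2)$, so that \eqref{lowering} applies.

\begin{lemma}\label{lemThresholds}
For large $\sigma$:
\begin{enumerate}
\item[(a)] $Q_{\sigma^+}(d)\succeq q^+$ and $q^-\succeq Q_{\sigma/b}(d)$ in $\{d<3\delta\}$;
\item[(b)] $q^-\succeq Q_\sigma(d)$ in $O$;
\item[(c)] $q^-\succeq Q_{\sigma/b}(x_n-\xi_n)$ in every cube $\xi+(0,\rho)^n$ contained in $\{d>\delta/2\}$;
\item[(d)] $Q_\sigma(H+\cdot)\ge Q_{b^2\sigma}$ and $\cL Q_\sigma(H+\cdot)\ge\cL Q_{b^2\sigma}$ on $(0,\rho)$, if $\delta/3\le H\le1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\varphi_1=\abs{\nabla\varphi_1\circ\pi}\,d\,(1+O(d))$. Since $\delta$ is small with respect to $\tau$,
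\begin{equation}\label{forcing}
\sigma^+d\ge(1+\tfrac\tau2)s^+\varphi_1,\qquad s^-\varphi_1\ge(1+\tfrac\tau2)\tfrac\sigma bd,\qquad s^-\varphi_1\ge(1+\tfrac\tau2)\sigma d.
\end{equation}
The first two inequalities hold in $\{d<4\delta\}$. The third holds in a fixed dilate of $O$.

Assume that $\nu$ is finite. In (a) and (b), the difference of the thresholds is at least $\tau sd/C$ by \eqref{forcing}, and their Laplacians are $O(sd)$ by \eqref{distance}. Statements (c) and (d) follow from the explicit formulas, since $\rho$ is small with respect to $\delta$. The case $\nu=-\infty$ is treated in the appendix.
\end{proof}

For $v\in H^1_0(\Omega)$, the equation of $q^\pm$ gives
\begin{multline}\label{expansion}
E(v-q^\pm)-E(-q^\pm)=\cI_{q^\pm}(v)-\frac\mu2\int_\Omega v^2\\
+\int_\Omega\int_0^v\bigl((s-s^\pm)\varphi_1+h-r(t-q^\pm)\bigr)\,dt\,dx.
\end{multline}
By the bound on $r$, the last integrand satisfies the following estimates.
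\begin{itemize}
\item For $q^-$ and $t\ge0$, it is at least $\frac12(s-s^-)\varphi_1-C_\tau$.
\item For $q^+$ and every $t$, it is at most $C_\tau+\frac12(\lambda_1-\mu)t_-$.
\end{itemize}

\subsection{Upper bounds on the energy}

We first construct a background $\underline u$ such that
\begin{equation}\label{background}
-q^+\le\underline u\le-q^-,\qquad\cE(\underline u)\le C_\tau.
\end{equation}
If $u\le0$, then \eqref{expansion} and $\mu<\lambda_1$ give
\[
E(u\vee(-q^-))-E(-q^-)\ge-C_\tau,\qquad E(u\wedge(-q^+))-E(-q^+)\ge-C_\tau.
\]
By \eqref{modular}, replacing $u$ by $u\wedge(-q^-)$ or by $u\vee(-q^+)$ increases $E$ by at most $C_\tau$. Applying both operations to some $u\le0$ with $\cE(u)\le1$ gives \eqref{background}.

Let $\gamma$ be the path of Proposition~\ref{propPath} for $\sigma^+$. Set $\gamma_{t,\xi}=\gamma(t)\circ\Phi_\xi$, extended by zero. Since $\gamma(t)$ is radial in $x'$, this function does not depend on a choice of tangent frame, and is continuous in $(t,\xi)$. Let
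\[
X=([0,1]\times\partial\Omega)^k,\qquad\bar q=Q_{\sigma^+}(d).
\]
For $\mathbf x=(t_i,\zeta_i)_{i\le k}\in X$ we define
\[
W_{\mathbf x}=\bigvee_{i=1}^k\gamma_{t_i,\zeta_i},\qquad u_{\mathbf x}=(W_{\mathbf x}-\bar q)\vee\underline u\quad\text{in $\{d<3\delta\}$},
\]
and $u_{\mathbf x}=\underline u$ elsewhere. By Lemma~\ref{lemThresholds}, $u_{\mathbf x}=\underline u$ wherever $W_{\mathbf x}=0$. The map $\mathbf x\mapsto u_{\mathbf x}$ is continuous and invariant under permutations of the $k$ factors.

\begin{lemma}\label{lemUpper}
We have $\int F(u_{\mathbf x})\le Ce$ and
\[
\cE(u_{\mathbf x})\le\sum_{i=1}^kJ(\gamma(t_i))+2(k-1)\eta e+C\eps e,
\]
where $J$ has threshold $Q_{\sigma^+}$. In particular $\cE(u_{\mathbf x})\le(k+2k\eta)e$ on $X$, and $\cE(u_{\mathbf x})\le(k-1+2k\eta)e$ on $\partial X$.
\end{lemma}

\begin{proof}
By \eqref{regular}, $e\le e(\sigma^+)\le(1+\eps)e$. We have $\cA(\gamma(t))+\cF(\gamma(t))\le Ce$, so that
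\[
\cI_{\bar q}(\gamma_{t,\xi})\le J(\gamma(t))+C\eps e.
\]
If $0\le v\le\gamma_{1,\xi}$, then \eqref{noneg} gives
\[
\cI_{\bar q}(v)\ge(1-\eps)J(v\circ\Phi_\xi^{-1})-2\eps\cF(\gamma(1))\ge-2\eta e.
\]
We add the vortices one at a time and use \eqref{modular}. This yields
\[
\cI_{\bar q}(W_{\mathbf x})\le\sum_iJ(\gamma(t_i))+2(k-1)\eta e+C\eps e.
\]
Also $\int F(u_{\mathbf x})=\cF_{\bar q}(W_{\mathbf x})\le Ce$, and $\Norm{W_{\mathbf x}}_{L^2}^2\le C\rho^2e$ by Poincar\'e's inequality.

Let $V=(W_{\mathbf x}-\bar q+q^+)_+$ and $Z=V\wedge(\underline u+q^+)$. Then $u_{\mathbf x}=(V-q^+)\vee\underline u$. Since $0\le Z\le q^+$, we have $\cI_{q^+}(Z)\ge0$. By \eqref{modular}, \eqref{expansion} and \eqref{lowering},
\begin{align*}
E(u_{\mathbf x})-E(\underline u)&=E(V-q^+)-E(Z-q^+)\\
&\le\cI_{q^+}(V)+C\Norm V_{L^2}^2+C_\tau\Norm V_{L^1}\\
&\le\cI_{\bar q}(W_{\mathbf x})+C_\tau\rho^2e+o(e).
\end{align*}
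We conclude by \eqref{background} and the smallness of $\rho$.
\end{proof}

\subsection{Lower bounds on the energy}

Let $c_1=(\theta-2)/(4\theta)$. We fix $C_1$ such that $\int F(u_{\mathbf x})\le C_1e$ on $X$ and $c_1C_1\ge2K+3$. We work in the closed bounded set
\[
\cS=\Bigl\{u\in H^1_0(\Omega):\cE(u)\le(K+1)e,\ \int_\Omega F(u)\le(C_1+1/c_1)e\Bigr\}.
\]
To $u\in\cS$ we associate
\[
v=(u+q^-)_+,\qquad\alpha_u=\tfrac12\abs{\nabla v}^2+B(q^-,v),\qquad w=(u+Q_\sigma(d))_+\ \text{ in $O$}.
\]
In the rest of the paper, $\cA$, $\cF$, $J$, $J_+$ and $\Theta$ refer to the threshold $Q_\sigma$, unless stated otherwise.

\subsubsection{Step 1: A priori estimates}

\begin{lemma}\label{lemApriori}
Uniformly for $u\in\cS$, we have $\Norm v_{L^2}^2=o(e)$ and
\[
\cE(u)\ge\int_\Omega\bigl(\alpha_u-F(u)\bigr)-o(e).
\]
Moreover, the function
\[
\omega_u=\alpha_u+F(u)+\bigl(\tfrac12\abs{\nabla w}^2+B(Q_\sigma(d),w)\bigr)\mathbf 1_{O'}
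\]
satisfies $\int_\Omega\omega_u\le Ce$.
\end{lemma}

\begin{proof}
Since $u\wedge(-q^-)\le0$, \eqref{modular} and \eqref{expansion} give
\begin{align*}
\cE(u)&\ge E(v-q^-)-E(-q^-)\\
&\ge\int_\Omega\Bigl(\alpha_u-F(u)-\frac\mu2v^2+\frac{s-s^-}2\varphi_1v-C_\tau v\Bigr).
\end{align*}
As $\mu<\lambda_1$ and $e\to\infty$, we obtain $\int\alpha_u\le Ce$ and $\int\varphi_1v\le C_\tau e/s$. By Lemma~\ref{lemGrowth}, $e/s=o(\sqrt e)$. Thus $v/\sqrt e$ tends to zero weakly in $H^1_0$, hence strongly in $L^2$. This proves the first two assertions.

For the last one, let $\chi$ be a cutoff supported in $O$ and equal to $1$ on $O'$. Apply \eqref{lowering} to $\chi v$, using Lemma~\ref{lemThresholds}(b). Since $T(\chi v)=w$ on $O'$, the bound follows.
\end{proof}

\subsubsection{Step 2: Cutting into cells}

Let $\rho'=\rho/(2b^2\sqrt n)$ and let $L$ be an integer. For $m\in\{1,\dots,L\}$, let $\cG_m$ be the grid of open cubes of side $\rho'$ with a vertex at $\frac{m\rho'}L(1,\dots,1)$. Its \emph{corridor} is the set of points at distance less than $\rho'/(2L)$ from the faces of the cubes.

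Every point lies in at most $n$ corridors. We say that $m$ is \emph{good} for $u$ if the integral of $\omega_u$ over the corridor of $\cG_m$ is at most $\eps e$. By Lemma~\ref{lemApriori}, we can fix $L$, independently of $\sigma$, so that every $u\in\cS$ has a good $m$.

For $P\in\cG_m$, we fix a smooth cutoff $\chi_P$ with values in $[0,1]$, compactly supported in $P$, and equal to $1$ on $P$ outside the corridor. A \emph{good partition} is the common refinement of at most $2K$ good grids. Its cells are the nonempty intersections of cubes, and their cutoffs are the corresponding products. If $P\cap\Omega\subset O'$, we set
\[
w_P=(\chi_Pw)\circ\Phi^{-1}.
\]
This function belongs to $H^1_0$ of a cube of side $\rho/b^2$.

\begin{lemma}\label{lemCut}
Let $u\in\cS$. For every good partition,
\begin{gather}
\sum_P\Bigl|\cA_{q^-}(\chi_Pv)-\int_P\alpha_u\Bigr|+\Bigl|\cF_{q^-}(\chi_Pv)-\int_PF(u)\Bigr|\le C\eps e,\label{cut1}\\
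\sum_{P\cap\Omega\subset O'}\Bigl(\cA(w_P)-\int_P\alpha_u\Bigr)_++\Bigl|\cF(w_P)-\int_PF(u)\Bigr|\le C\eps e.\label{cut2}
\end{gather}
If another good partition, with cells $P'$, refines it and $\hat w_P=\sum_{P'\subset P}w_{P'}$, then
\begin{equation}\label{cut3}
\sum_{P\cap\Omega\subset O'}\abs{J_+(w_P)-J_+(\hat w_P)}+\abs{\Theta(w_P)-\Theta(\hat w_P)}\le C\eps e.
\end{equation}
\end{lemma}

\begin{proof}
On $P$ outside the corridors, $\chi_Pv=v$ and $\chi_Pw=w$. In the corridors, all the energy densities of $\chi_Pv$ and $\chi_Pw$ are bounded by $C\omega_u+C\abs{\nabla\chi_P}^2v^2$, because $w\le v$. The total integral of this bound over the corridors is at most $C\eps e+o(e)$. This proves \eqref{cut1} and \eqref{cut3}, and the estimate for $\cF$ in \eqref{cut2}.

By \eqref{lowering}, $\cA_{q^-}(\chi_Pv)\ge\cA_{Q_\sigma(d)}(T(\chi_Pv))-o(e)$. The density on the right is nonnegative, and $T(\chi_Pv)=w$ on $P$ outside the corridors. The number of cells does not depend on $\sigma$, so \eqref{cut2} follows.
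\end{proof}

\subsubsection{Step 3: Essential and vanishing vortices}

For $i\le k$ we set
\begin{gather*}
\Theta_i^m(u)=\sum_{P\in\cG_m,\ P\cap U_i\ne\emptyset}\Theta(w_P),\\
\beta_i(u)=\int_{U_i}(x'-\xi_i')\,\alpha_u,\qquad\cR(u)=\int_{\Omega\setminus\bigcup_iU_i}\alpha_u.
\end{gather*}
These functions are continuous on $\cS$. The closed sets
\begin{align*}
Y_i^-&=\{u\in\cS:\Theta_i^m(u)\le\eta e/2\text{ for some good $m$}\},\\
Y_i^+&=\{u\in\cS:\Theta_i^m(u)\ge\eta e/2\text{ for some good $m$}\}
\end{align*}
cover $\cS$. The continuous function
\[
\psi_i(u)=1\wedge\dist(u,Y_i^-)-1\wedge\dist(u,Y_i^+)
\]
is therefore negative outside $Y_i^+$, positive outside $Y_i^-$, and zero on $Y_i^-\cap Y_i^+$. The equation $\psi_i=0$ plays the role of a Nehari constraint in $U_i$. We set
\[
\Pi=(\psi_i,\beta_i)_{i\le k}:\cS\to\R^{kn}.
\]

\begin{proposition}\label{propLower}
Let $u\in\cS$ satisfy $\Pi(u)=0$ and $\cR(u)\le\kappa e$. Then $\cE(u)\ge(k-k\eta)e$. If moreover $\cE(u)\le(k+2k\eta)e$, then $\cR(u)<\kappa e$, and for every $i$ the function $\alpha_u$ has positive integral on $U_i\cap\{\abs{x'-\xi_i'}\le\delta/8\}$.
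\end{proposition}

\begin{proof}
Choose good $m_i$ and $m_i'$ with $\Theta_i^{m_i}(u)\le\eta e/2\le\Theta_i^{m_i'}(u)$. Let $\cG$ be the common refinement of these grids. Let $\mathcal C_i$ be the set of cubes of $\cG_{m_i}$ that meet $U_i$. Let $\Omega_0$ be the part of $\Omega$ outside all the cubes of $\mathcal C_1,\dots,\mathcal C_k$.

\emph{The vortices in $\Omega_0$ are vanishing.} Let $P$ be a cell of $\cG$ that meets $\Omega_0$. It meets no $U_i$, so $\cA_{q^-}(\chi_Pv)\le2\kappa e$ by \eqref{cut1}. We lower the threshold to $Q_{\sigma/b}$, using Lemma~\ref{lemThresholds}(a) and a boundary chart if $P$ meets $\{d<\delta\}$, and Lemma~\ref{lemThresholds}(c) otherwise. By \eqref{regular}, the resulting function has
\[
\cA\le5\kappa e<c_0e(\sigma/b).
\]
By Lemma~\ref{lemCell}(ii), it satisfies $\cF\le\frac12\cA$. Hence $\cF_{q^-}(\chi_Pv)\le\frac34\cA_{q^-}(\chi_Pv)+o(e)$.

For $P\in\mathcal C_i$, set $\Delta_P=(\int_P\alpha_u-\cA(w_P))_+$. We combine Lemma~\ref{lemApriori}, \eqref{cut1}, \eqref{cut2} and $J=J_+-\Theta$, and obtain
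\begin{equation}\label{master}
\cE(u)\ge\sum_{i=1}^k\sum_{P\in\mathcal C_i}\bigl(J_+(w_P)+\Delta_P\bigr)+\frac14\int_{\Omega_0}\alpha_u-\frac{k\eta e}2-C\eps e.
\end{equation}

\emph{Each $U_i$ carries an essential vortex.} We have $\Theta_i^{m_i'}(u)\ge\eta e/2$, and $\eps$ is small with respect to $\eta$. By \eqref{cut3} and the subadditivity of $\Theta$ on functions with disjoint supports, there is a cell $P'$ of $\cG$, within distance $\rho$ of $U_i$, such that $\Theta(w_{P'})>0$. By Lemma~\ref{lemCell}(i) and \eqref{cut2},
\[
\int_{P'}\alpha_u\ge e-C\eps e>\kappa e.
\]
Thus $P'$ meets $U_i$, and is contained in a cube $P_i\in\mathcal C_i$. Lemma~\ref{lemCell}(i), applied to $\hat w_{P_i}$, and \eqref{cut3} give
\[
J_+(w_{P_i})\ge e-C\eps e.
\]
With \eqref{master}, this proves that $\cE(u)\ge(k-k\eta)e$.

\emph{Location of the essential vortices.} Assume now that $\cE(u)\le(k+2k\eta)e$. By Lemma~\ref{lemCell}(ii),
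\[
J_+(w_P)\ge\min\bigl(\tfrac12\cA(w_P),c_0e\bigr)
\]
for every $P\in\mathcal C_i$. Since $\eta$ is small, \eqref{master} implies that
\begin{equation}\label{concentration}
\int_{\Omega\setminus\bigcup_iP_i}\alpha_u\le C\eta e,\qquad J_+(w_{P_i})\le e+C\eta e.
\end{equation}
If $d\ge\delta/3$ on $P_i$, then Lemmas~\ref{lemCell}(i) and \ref{lemThresholds}(d), with \eqref{regular}, give
\[
J_+(w_{P_i})\ge e(b^2\sigma,\rho/b^2)-C\eps e\ge2e-C\eps e.
\]
This contradicts \eqref{concentration}. Hence $d<\delta/2$ on $P_i\cap\Omega$.

Finally, $\int_{P_i\cap U_i}\alpha_u\ge e-C\eps e-\kappa e\ge e/2$. Since $\beta_i(u)=0$, \eqref{concentration} gives
\[
\abs{x'-\xi_i'}\le\rho+C\eta\delta\le\delta/8\qquad\text{on $P_i\cap\Omega$}.
\]
Therefore $P_i\cap\Omega\subset U_i$, and $\cR(u)\le C\eta e<\kappa e$.
\end{proof}

\subsection{The minimax argument}

\subsubsection{Step 1: The degree of the initial family}

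Let $D_i=\{\zeta\in\partial\Omega:\abs{\zeta'-\xi_i'}\le\delta/2\}$, in the chart $\Phi$, and let $X_0=\prod_i([0,1]\times D_i)\subset X$.

\begin{lemma}\label{lemDegree}
We have $\cR(u_{\mathbf x})=0$ on $X_0$. The map $\mathbf x\mapsto\Pi(u_{\mathbf x})$ does not vanish on $\partial X_0$ and has degree $\pm1$ on $X_0$. Every $\mathbf x\in X$ with $\Pi(u_{\mathbf x})=0$ and $\cR(u_{\mathbf x})\le\kappa e$ belongs to the interior of $X_0$, up to a permutation.
\end{lemma}

\begin{proof}
By \eqref{background}, the functions $v$, $w$ and $\omega_{u_{\mathbf x}}$ vanish outside the supports of the $\gamma_{t_i,\zeta_i}$. These supports lie within distance $C\rho$ of the points $\zeta_i$. Proposition~\ref{propLower} then gives the last assertion. On $X_0$, the $i$th support is contained in $U_i$, so that $\cR=0$. We examine the faces of $X_0$.

If $t_i=0$, then $w=0$ near $U_i$. Thus $\Theta_i^m=0$ for every $m$, and $\psi_i<0$.

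If $t_i=1$, let $u'\in\cS$ be the function constructed from the $i$th vortex alone. By Lemma~\ref{lemUpper} with $k=1$, $\cE(u')\le-\eta e+C\eps e$. Every $m$ that is good for $u_{\mathbf x}$ is good for $u'$. By Lemma~\ref{lemApriori} and \eqref{cut2},
\[
\cE(u')\ge-\Theta_i^m(u')-C\eps e=-\Theta_i^m(u_{\mathbf x})-C\eps e.
\]
Hence $\Theta_i^m(u_{\mathbf x})>\eta e/2$ for every good $m$, and $\psi_i>0$.

If $\zeta_i\in\partial D_i$, then $\beta_i\cdot(\zeta_i'-\xi_i')\ge0$. The inequality is strict unless $v=0$ in $U_i$, and in that case $\psi_i<0$.

The linear homotopy to $\mathbf x\mapsto(t_i-\frac12,\zeta_i'-\xi_i')_{i\le k}$ therefore has no zero on $\partial X_0$.
\end{proof}

\subsubsection{Step 2: Deformation}

\begin{lemma}\label{lemFlow}
Assume that $E$ has no critical point with $\abs{\cE-ke}\le3k\eta e$. Then there is a continuous map $\Psi:[0,1]\times X\to\cS$, invariant under permutations, such that $\Psi(0,\mathbf x)=u_{\mathbf x}$, the function $\cE(\Psi(\cdot,\mathbf x))$ is nonincreasing, and $\cE(\Psi(1,\mathbf x))\le(k-2k\eta)e$.
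\end{lemma}

\begin{proof}
Write $\mathcal H(u)=\int F(u)$. Since $E(u)=E(u_+)+E(-u_-)$, we have $E(u_+)\le\cE(u)$. For $u\in\cS$ and large $\sigma$, it follows that
\begin{align*}
\langle E'(u),u_+\rangle&\le2E(u_+)+2\mathcal H(u)-\int f(u)u_++C\int u_+\\
&\le(2K+3)e-3c_1\int f(u)u_+.
\end{align*}
If $\mathcal H(u)\ge C_1e$, we deduce that
\begin{equation}\label{AR}
\langle E'(u)+c_1\mathcal H'(u),u_+\rangle\le-c_1C_1e<0.
\end{equation}

The set $\mathcal T=\{u\in\cS:\abs{\cE(u)-ke}\le2k\eta e\}$ is closed and bounded, and contains no critical point. Hence $\Norm{E'}$ has a positive lower bound on $\mathcal T$. At $u\in\mathcal T$, choose the vector $u_+$ if $\mathcal H(u)\ge C_1e$, and the unit vector opposite to the gradient of $E$ otherwise. A partition of unity yields a bounded locally Lipschitz vector field $V$ on $H^1_0(\Omega)$ with the following properties:
\begin{itemize}
\item $\langle E',V\rangle\le0$ everywhere, and $\langle E',V\rangle$ has a negative upper bound on $\mathcal T$;
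\item $V=0$ where $\abs{\cE-ke}\ge3k\eta e$;
\item $\langle E'+c_1\mathcal H',V\rangle\le0$ where $\mathcal H\ge C_1e$, by \eqref{AR}.
\end{itemize}
Along a flow line of $V$, the energy decreases by at most $6k\eta e<e$. On a flow line issued from $u_{\mathbf x}$ we therefore have $\mathcal H\le(C_1+1/c_1)e$, so that the line stays in $\cS$. It reaches $\{\cE\le(k-2k\eta)e\}$ in a time bounded independently of $\mathbf x$. We rescale this time to $1$.
\end{proof}

\subsubsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{propMain}]
Assume that there is no such critical point, and let $\Psi$ be given by Lemma~\ref{lemFlow}. Consider the compact set
\[
Y=\{y\in[0,1]\times X:\cR(\Psi(y))\le\kappa e\}.
\]
By Proposition~\ref{propLower} and Lemmas~\ref{lemUpper} and \ref{lemFlow}, the map $\Pi\circ\Psi$ has no zero at the points of $Y$ where $\cR\circ\Psi=\kappa e$. It has none either at the points of $Y$ in $\{1\}\times X$ or in $[0,1]\times\partial X$.

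We approximate $\Pi\circ\Psi$ uniformly by a smooth map $\tilde\Pi$, and make it invariant under permutations by averaging. The set $\Sigma\subset[0,1]\times X$ where two of the $k$ factors coincide has dimension $kn+1-n<kn$. By Sard's theorem, there is an arbitrarily small $a\in\R^{kn}\setminus\tilde\Pi(\Sigma)$ that is a regular value of both $\tilde\Pi$ and $\tilde\Pi(0,\cdot)$.

If the approximation is close enough, $\tilde\Pi^{-1}(a)\cap Y$ is a compact one-dimensional manifold whose boundary lies in $\{0\}\times X$. The symmetric group acts freely on it. The quotient is again a compact one-dimensional manifold, and so has an even number of boundary points. By Lemma~\ref{lemDegree}, these points correspond bijectively to the solutions of $\tilde\Pi(0,\mathbf x)=a$ in $X_0$. Their number is odd, since the degree is $\pm1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm1} and \ref{thm2}]
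Since $3K\eta<1/2$, the solutions $u_1,\dots,u_K$ of Proposition~\ref{propMain} have distinct energies. Thus $\cN(s)\ge K$ whenever $\sigma=As/(1+\tau)^2$ is regular and large. As $K$ is arbitrary, both theorems follow from Lemma~\ref{lemRegular}.
\end{proof}

\appendix

\section{Thresholds for an infinite slope}

Assume that $\nu=-\infty$. Let $q$ solve $-\Delta q+M(q)=s\psi$ with zero boundary values, where $\psi\ge0$ is Lipschitz and vanishes on the boundary. This covers $q^\pm$. It also covers $Q_\sigma$, extended evenly to $(0,2)$, with $\psi(t)=\min(t,2-t)$.

The solution exists by convex minimization. By the maximum principle, it is unique, nonnegative and nondecreasing in $s$, and $M(q)\le s\max\psi$. The function $Q_\sigma'$ satisfies $-(Q_\sigma')''+M'(Q_\sigma)Q_\sigma'=\sigma$ on $(0,1)$, with $Q_\sigma'(0)\ge0=Q_\sigma'(1)$. Hence $Q_\sigma'\ge0$.

\begin{lemma}\label{lemScreen}
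As $s\to\infty$, we have $M(q)=s\psi+o(s)$, $\Delta q=o(s)$ and $\nabla q=o(s)$, uniformly.
\end{lemma}

\begin{proof}
Since $M(t)/t\to\infty$, we have $q=o(s)$. Fix $\epsilon>0$ and a point $x_0$. The function $q-\epsilon s\abs{x-x_0}^2$ attains its maximum at a point $x_1$ with $\abs{x_1-x_0}=o(1)$ and $q(x_0)\le q(x_1)$. If $x_1$ is on the boundary, then $q(x_0)=0$. Otherwise
\[
M(q(x_0))\le M(q(x_1))\le s\psi(x_1)+2n\epsilon s.
\]
In the same way, at a minimum point $x_2$ of $q+\epsilon s\abs{x-x_0}^2$, either $\psi(x_2)=0$ or $M(q(x_0))\ge s\psi(x_2)-2n\epsilon s$. This proves the first assertion, and hence the second. The third follows from elliptic estimates.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemThresholds} for $\nu=-\infty$]
Consider first (c) and (d). Since $\rho$ is small with respect to $\delta$, the right-hand sides of the equations of the two thresholds are ordered, with a gap of order $s\delta$. By Lemma~\ref{lemScreen}, the values of $M$ at the two thresholds are strictly ordered. So are the thresholds.

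Consider now (a) and (b). By \eqref{distance} and Lemma~\ref{lemScreen},
\[
\cL\bigl(Q_\sigma(d)\bigr)=\sigma d+O(d)\bigl(\abs{Q_\sigma'}+\abs{Q_\sigma''}\bigr)=\sigma d\,(1+o(1)).
\]
Let $q_1\succeq q_2$ be one of the three relations to be proved. By \eqref{forcing}, we have $\cL q_1-\cL q_2\ge c\tau s\varphi_1$ in a region $\tilde O$ slightly larger than the one considered. By Lemma~\ref{lemScreen}, $q_2=o(s)\varphi_1$ there.

Choose a smooth function $\chi\ge0$ that vanishes on the smaller region, equals $1$ on $\Omega\cap\partial\tilde O$, and has zero normal derivative on $\partial\Omega$. Then $\Delta(\varphi_1\chi)$ vanishes on $\partial\Omega$, so that $\abs{\Delta(\varphi_1\chi)}\le C'\varphi_1$ with $C'$ independent of $s$. For $\epsilon=c\tau/C'$, the function $\tilde q=q_1+\epsilon s\varphi_1\chi$ satisfies $\cL\tilde q\ge\cL q_2$ in $\tilde O$. For large $s$, it also satisfies $\tilde q\ge q_2$ on $\partial\tilde O$. The maximum principle gives $\tilde q\ge q_2$ in $\tilde O$, and hence $q_1\ge q_2$ where $\chi=0$.
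\end{proof}

\end{document}
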